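\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}

\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\cG{{\mathcal G}}
\def\a{\alpha}
\def\b{\beta}
\def\si{\sigma}
\def\om{\omega}
\def\ex{{\mathrm e}}
\def\sd{\mathbin{\triangle}}
\def\odd{\operatorname{odd}}
\def\la{\langle}
\def\ra{\rangle}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}
\title{Borel type bounds for the Edwards--Anderson spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Consider the $\pm J$ Edwards--Anderson spin glass in dimension $d$, at any temperature above the Sherrington--Kirkpatrick critical temperature. We prove that the free energy and the inverse spin glass susceptibility have asymptotic expansions to all orders in $1/(2d)$, with errors of Borel type. The range of temperatures is optimal: outside it, the susceptibility tends to infinity with $d$.
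\end{abstract}

\section{Introduction}
Let $\TT=(\ZZ/N\ZZ)^d$ be the nearest neighbour torus, with $N$ even and $N>2d$, and let $|x|$ be the graph distance from $0$ to $x$. Give the edges independent uniform signs $J_e$. For $\si\in\{\pm1\}^\TT$ and $B\subset\TT$ write $\si_B=\prod_{x\in B}\si_x$; an edge is regarded as a two-point set. The Edwards--Anderson model \cite{EA} is the random probability measure $Z^{-1}\exp(\b\sum_eJ_e\si_e)$. We write $\la\cdot\ra$ for its expectation and $\EE$ for the average over the signs. Set
\[
G(x)=\EE\la\si_0\si_x\ra^2,\qquad \chi=\sum_{x\in\TT}G(x),\qquad f=N^{-d}\,\EE\log\frac{Z}{\EE Z}.
\]
Thus $\chi$ is the spin glass susceptibility, and $f$ is the quenched free energy minus the explicit annealed one. Our estimates are uniform in $N$, so they pass to every limit as $N\to\infty$. The natural variables are
\[
s=1/(2d),\qquad w=\tanh^2\b,\qquad t=w/s .
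\]

When $d\to\infty$ with $t$ fixed, one expects to recover the Sherrington--Kirkpatrick model \cite{SK}, whose critical point is $t=1$. High temperature series in general dimension go back to Fisch and Harris \cite{FH}, and expansions about $d=\infty$ were developed by Fisher and Singh \cite{FS} and by Georges, M\'ezard and Yedidia \cite{GMY}. Regrouping the high temperature series in powers of $s$ gives
\be\label{first}
\chi^{-1}=1-t+t^2s+(7t^4-t^3)s^2+\dots,\qquad f=-\tfrac1{16}t^4s^2+\dots
\ee
These calculations are formal, and it has been an open problem to show that they describe the model. The high temperature phase of the Sherrington--Kirkpatrick model itself is well understood \cite{ALR}. On the lattice, comparison with percolation \cite{Newman} needs $\tanh\b=O(1/d)$, that is $t=O(s)$. The methods of Fr\"ohlich and Zegarli\'nski \cite{FZ} for square summable interactions are designed for sufficiently high temperature. We know of no published proof of even the leading term of $\chi^{-1}$ for all $t<1$.

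For self-avoiding walk and bond percolation, the lace expansion yields $1/d$ expansions to all orders \cite{HS,HofS}. Graham \cite{Graham} proved that the errors for self-avoiding walk are of Borel type. We obtain errors of the same strength for the spin glass.

\begin{thm}\label{main}
There are polynomials $\a_n(t)$ and $\varphi_n(t)$ with rational coefficients, beginning as in \eqref{first}, with the following property. For each $t_0<1$ there is a constant $C_1$ such that for all $d$, all $N$, all $t\in[0,t_0]$ and all $M\ge1$,
\[
\Bigl|\chi^{-1}-\sum_{n=0}^{M-1}\a_n(t)s^n\Bigr|\le C_1^Ms^MM!,\qquad
\Bigl|f-\sum_{n=0}^{M-1}\varphi_n(t)s^n\Bigr|\le C_1^Ms^MM!
\]
\end{thm}

\begin{thm}\label{sharp}
If $t\ge1$ is fixed, then $\chi\to\infty$ as $d\to\infty$, uniformly in $N$.
\end{thm}

The organising idea comes from \cite{Graham}. A graph that closes up must use each of its coordinate directions twice. Its contribution can therefore be estimated in a dimension comparable to its size, and then multiplied by a binomial coefficient in $d$. This gives factorial bounds, and it allows an expansion to be run to an order proportional to $d$. Beyond that order the required inequality is automatic. No lace expansion is available for the spin glass, so we apply the idea to a cavity recursion for the remainder of the high temperature series.

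Section \ref{sec:borel} discusses what the theorems do and do not say. The coefficients are defined in Section \ref{sec:formal} and bounded in Section \ref{sec:factorial}. Section \ref{sec:corr} contains the correlation estimates, and Section \ref{sec:rem} the bound on the remainder. The theorems are proved in Sections \ref{sec:proof} and \ref{sec:sharp}.

\section{Borel summability and the critical point\label{sec:borel}}
Taking $M$ proportional to $d$ in Theorem \ref{main} shows that the series determine $\chi^{-1}$ and $f$ up to an error $\ex^{-cd}$. By Lemma \ref{coeff} below, their Borel transforms converge near the origin. We do not prove Borel summability. As in \cite{Graham}, the usual criterion \cite{Sokal} would require an extension of the model to complex $s$.

Together the two theorems show that $\chi^{-1}\to\max\{1-t,0\}$ for every $t$, so the mean-field critical temperature is recovered in the limit. At finite $d$, the predicted critical point is the formal root of $\sum_n\a_n(t)s^n=0$,
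\[
t_*=\sum_nt_ns^n=1+s+8s^2+\dots
\]
Its coefficients also grow at most factorially. Indeed, by Lemma \ref{coeff} and Rouch\'e's theorem, $\sum_{j\le n}\a_j(t)s^j$ has exactly one root in $|t-1|<1/2$ when $|s|\le c/n$. This root is analytic in $s$, and Cauchy's estimate gives $|t_n|\le(n/c)^n$ for $n\ge1$. We do not prove that $\chi$ diverges near $t_*$ when $d$ is fixed and $N\to\infty$. That would establish the existence of a spin glass transition in finite dimension, a question which our results leave open.

\section{The expansions in powers of $s$\label{sec:formal}}
Let $\tau_e=\tanh(\b J_e)=\pm\sqrt w$. For a set of edges $F$, let $\tau^F=\prod_{e\in F}\tau_e$, and let $\partial F$ be the set of vertices of odd degree in $F$. For a subgraph $H$ of $\TT$ and a set $B$ of its vertices, put
\[
Z_H(B)=\sum_{F\subset E(H):\,\partial F=B}\tau^F,\qquad a_H(B)=Z_H(B)/Z_H(\emptyset).
\]
By the high temperature expansion, $a_H(B)$ is the expectation of $\si_B$ in the model on $H$, and $Z/\EE Z=Z_\TT(\emptyset)$. We omit $H$ when $H=\TT$.

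Let $v\in B$. For a set $S$ of neighbours of $v$ in $H$, write $\tau_S=\prod_{y\in S}\tau_{vy}$. Summing over the edges at $v$ gives the cavity identity
\be\label{cavity}
a_H(B)=\frac1W\sum_{|S|\text{ odd}}\tau_S\,a_{H-v}\bigl((B\setminus v)\sd S\bigr),\qquad
W=\sum_{|S|\text{ even}}\tau_S\,a_{H-v}(S).
\ee
It also holds for formal power series in indeterminates $\tau_e$. Let $a^{(k)}_H(B)$ be the homogeneous part of degree $k$ of the series $a_H(B)$. The coefficient of a monomial can be computed after deleting all edges outside its support. In particular it vanishes unless every component of the support meets $B$, since any other component cancels from the ratio.

Each edge has a direction $i\in\{1,\dots,d\}$. Let $\odd(B)$ be the set of $i$ for which $\sum_{y\in B}y_i$ is odd; this makes sense because $N$ is even.

\begin{lem}\label{directions}
Consider a monomial that appears in $a_H(B)$. It uses every direction in $\odd(B)$. If it uses a direction outside $\odd(B)$, then it does so on at least two distinct edges.
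\end{lem}
\begin{proof}
If $\partial F=B$, then $F$ has an odd number of edges in direction $i$ exactly when $i\in\odd(B)$. Applying this to $Z_H(B)$ proves the first claim. Suppose that $i\notin\odd(B)$ and that the support has a single edge $e$ in direction $i$. On the support, no $F$ with $\partial F=B$ or $\partial F=\emptyset$ contains $e$. The ratio is then independent of $\tau_e$, a contradiction.
\end{proof}

To expand $\chi^{-1}$, give each edge its own parameter $w_e=\tau_e^2$. Averaging over signs term by term makes $G_H(x,y)=\EE\,a_H(\{x\}\sd\{y\})^2$ a matrix of formal series in the $w_e$. Its constant term is the identity. Let $\Gamma_H$ be its inverse.

\begin{lem}\label{inverse}
A monomial of degree $k\ge1$ in $\Gamma_\TT(x,y)$ has connected support containing $x$ and $y$. If $k\ge2$, it uses at most $k/2$ directions.
\end{lem}
\begin{proof}
Let $H$ consist of all the vertices and the edges of the support. The matrix $G_H$ is block diagonal over the components of $H$, and each block depends only on its own edges. This gives the first claim, and we may restrict to the component in question.

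Suppose that $e=\{u,v\}$ is a bridge, joining $H_1\ni u$ to $H_2\ni v$. Then $G_H$ agrees with $G_{H_i}$ on $H_i$, and $G_H(x,y)=G_{H_1}(x,u)w_eG_{H_2}(v,y)$ for $x\in H_1$, $y\in H_2$. Multiplying out shows that
\be\label{bridge}
\Gamma_H=\Gamma_{H_1}\oplus\Gamma_{H_2}+\frac1{1-w_e^2}\begin{pmatrix}w_e^2&-w_e\\-w_e&w_e^2\end{pmatrix},
\ee
where the last matrix acts on the coordinates $u,v$. So a monomial whose support has a bridge is a power of a single $w_e$. Otherwise every edge lies on a cycle, and every direction used appears on at least two edges.
\end{proof}

Now set $w_e=w$. Let $g_k(x)$ and $\Gamma_k(x)$ be the coefficients of $w^k$ in $G_\TT(0,x)$ and $\Gamma_\TT(0,x)$. By translation invariance, $\chi^{-1}=\sum_k\sum_x\Gamma_k(x)w^k$ as a formal series. If $N>2k+1$, the terms of order $k$ are the same as on $\ZZ^d$, and we use these values as the definition. Sorting monomials by their set of directions gives
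\be\label{pk}
\chi^{-1}=1-t+\sum_{k\ge2}p_k(d)w^k,\qquad p_k(d)=\sum_{1\le D\le k/2}\binom dDc_{k,D},
\ee
with integers $c_{k,D}$ that do not depend on $d$.

For the free energy, let $e$ be an edge at $0$ in direction $1$, and let $u=\EE[\tau_ea(e)]$. Since $\tau_e\partial_{\tau_e}\log Z_\TT(\emptyset)=\tau_e(a(e)-\tau_e)/(1-w)$, we have the exact identity
\be\label{energy}
2w\,\frac{\partial f}{\partial w}=\frac{d\,(u-w)}{1-w}.
\ee
Define $u_k$ by $u_kw^k=\EE[\tau_ea^{(2k-1)}(e)]$, so that $u_1=1$. A product of $\tau$'s has non-zero mean only if each edge occurs an even number of times. Thus direction $1$ occurs at least twice, and by Lemma \ref{directions} any other direction used occurs at least four times. Hence, formally,
\be\label{fk}
f=\sum_{k\ge2}f_k(d)w^k,\qquad f_k=\frac d{2k}\sum_{j=2}^ku_j,\qquad u_k=\sum_{0\le D\le(k-1)/2}\binom{d-1}Dc'_{k,D},
\ee
with integers $c'_{k,D}$ that do not depend on $d$.

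Substitute $w=ts$ and $d=1/(2s)$ in \eqref{pk} and \eqref{fk}. Only finitely many $k$ contribute to each power of $s$, and we define $\a_n(t)$ and $\varphi_n(t)$ to be the coefficients of $s^n$. Up to order $s^2$ only single edges and squares contribute. By \eqref{bridge}, single edges contribute $-2dw/(1+w)$ to $\chi^{-1}$. To leading order, each square at the origin contributes $14w^4$ to $\chi^{-1}$, and each square of $\TT$ contributes $-w^4/2$ to $N^df$. This gives \eqref{first}.

\section{Factorial bounds on the coefficients\label{sec:factorial}}
Until Section \ref{sec:proof} we assume $t\le1$, and $C$ denotes an absolute constant that may change from line to line.

\begin{lem}\label{coeff}
There is a constant $C_2\ge1$ such that for $k\ge2$, each of $s^kp_k(d)$ and $s^kf_k(d)$ has the form
\[
\sum_{k/4\le n\le k}q_{k,n}s^n,\qquad |q_{k,n}|\le C_2^kk^n.
\]
Consequently $|\a_n(t)|,|\varphi_n(t)|\le C^nn!$ for $n\ge1$ and complex $|t|\le2$. Also,
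\be\label{Gamma1}
\sum_x|\Gamma_k(x)|\,w^k\le(C_2ks)^{k/2},\qquad 2\le k\le d.
\ee
\end{lem}

We first compare the high temperature series with the moments of a Gaussian field. Write $A\prec A'$ if every coefficient of $A'$ is at least the absolute value of the corresponding coefficient of $A$. Let $T_H$ be the adjacency matrix of $H$ with entries $\tau_e$, and let $R_H=\sum_{n\ge0}T_H^n$. For a list $B$ of vertices, possibly with repetitions, define
\[
h_H(B)=\sum_{\text{pairings of }B}\ \prod_{\text{pairs }\{x,y\}}R_H(x,y).
\]

\begin{lem}\label{majorant}
For every set $B$ we have $a_H(B)\prec h_H(B)$. For real values of the $\tau_e$, the part of degree $k$ satisfies $|h_H^{(k)}(B)|\le(6\|T_H\|)^k$.
\end{lem}
\begin{proof}
We use induction on the number of vertices of $H$. The case $B=\emptyset$ is trivial. Take $v\in B$, let $B'=B\setminus v$, and put
\[
X=\sum_{y,y'}\tau_{vy}R_{H-v}(y,y')\tau_{y'v},\qquad Y(x)=\sum_y\tau_{vy}R_{H-v}(y,x).
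\]
Since $1\prec R_{H-v}(y,y)$, we have $h_{H-v}(B'\sd S)\prec h_{H-v}(B',S)$, where the last argument is the concatenated list. In \eqref{cavity}, dominate the sum over sets of size $j$ by $1/j!$ times the sum over $j$-tuples. Let $U\subset B'$ be the set of points paired with members of the tuple. The other members are paired among themselves, and sum to $\ex^{X/2}$. So the numerator in \eqref{cavity} is dominated by $\ex^{X/2}\Sigma$, where
\[
\Sigma=\sum_{U\subset B',\ |U|\text{ odd}}h_{H-v}(B'\setminus U)\prod_{x\in U}Y(x).
\]
In the same way $W-1\prec\ex^{X/2}-1$. Using $\ex^{X/2}\prec(1-X/2)^{-1}$, we get $1/W\prec(1-X/2)/(1-X)$, and so $a_H(B)\prec\Sigma/(1-X)$.

Splitting walks at their visits to $v$ gives, for $x,x'\ne v$,
\[
R_H(v,x)=\frac{Y(x)}{1-X},\qquad R_H(x,x')=R_{H-v}(x,x')+\frac{Y(x)Y(x')}{1-X}.
\]
For each $U$, pair one of its points with $v$ and the rest among themselves. This shows $\Sigma/(1-X)\prec h_H(B)$, and completes the induction.

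For the second claim let $|B|=2n$. We may assume $1\le n\le k$ and $T_H\ne0$, as the other cases are trivial. Let $A$ be the restriction to $B\times B$ of $zT_H(1-zT_H)^{-1}$, where $|z|=1/(2\|T_H\|)$, so that $\|A\|\le1$. With independent uniform signs $\xi_x$, the sum over pairings of the products of entries of $A$ is the mean of
\[
\frac1{n!}\Bigl(\frac12\sum_{x,y\in B}A(x,y)\xi_x\xi_y\Bigr)^n\prod_{x\in B}\xi_x .
\]
Its modulus is at most $n^n/n!\le\ex^k$. Now apply Cauchy's estimate in $z$.
\end{proof}

Consider a product $\prod_ia_{H_i}^{(k_i)}(B_i)$. A \emph{term} of it is a choice of one monomial from each factor. The \emph{weight} of the term is the absolute value of the product of the coefficients, times the mean of the product of the monomials. The mean of the whole product is at most the total weight in absolute value.

\begin{lem}\label{lowdim}
There is a constant $C_3$ with the following property. Let $\rho\ge1$ be an integer, and let $I$ be a set of at most $\rho$ directions. Suppose that the $B_i$ lie in the subtorus spanned by $I$, within distance $\rho$ of $0$, and that $k=\sum_ik_i\le\rho$. Then the terms using only directions in $I$ have total weight at most $(C_3\rho w)^{k/2}$.
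\end{lem}
\begin{proof}
Let $\Lambda$ be the ball of radius $2\rho$ in the subtorus. Monomials have non-negative means. So by Lemma \ref{majorant}, the total weight is at most
\[
\EE\prod_ih_\Lambda^{(k_i)}(B_i)\le6^k\,\EE\|T_\Lambda\|^k.
\]
We use a theorem of Bandeira and van Handel \cite[Corollary 3.12]{BvH}. Let $X$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent, symmetrically distributed and bounded by $1$. If $\sum_j\EE X_{ij}^2\le\Delta$ for all $i$, then
\[
\PP\bigl(\|X\|\ge3\sqrt\Delta+y\bigr)\le n\,\ex^{-y^2/C},\qquad y\ge0.
\]
For $X=T_\Lambda/\sqrt w$ we can take $\Delta=2\rho$, and $n\le2^\rho\binom{3\rho}\rho\le16^\rho$. Integrating the tail gives
\be\label{norm}
\EE\|T_\Lambda\|^k\le(C\rho w)^{k/2},\qquad k\le\rho.
\ee
The lemma follows.
\end{proof}

We pass from low to high dimension by means of the inequality
\be\label{binom}
\sum_{D\le D_0}\binom dD\le(d/K)^{D_0}(1+K/d)^d\le\ex^K(d/K)^{D_0},\qquad 1\le K\le d.
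\ee

\begin{proof}[Proof of Lemma \ref{coeff}]
Since $\tau_e=a^{(1)}(e)$, Lemma \ref{lowdim} with $\rho=2k$ gives $|c'_{k,D}|\le(Ck)^k$.

Next fix a set $I$ of at most $k$ directions, and delete the edges in all other directions. For a matrix of polynomials in the $w_e$, add up the absolute values of all the coefficients in a row, and take the maximum over rows. This norm is submultiplicative. By Lemma \ref{majorant} and \eqref{norm} with $\rho=2k$, the part of $G_\TT$ of degree $j$, for $1\le j\le k$, has norm at most
\[
w^{-j}\sum_{i+i'=2j}\sum_y\EE\bigl[T^i(0,y)T^{i'}(0,y)\bigr]=(2j+1)\,w^{-j}\,\EE\,T^{2j}(0,0)\le(Ck)^j.
\]
Expand $\Gamma_\TT=\sum_l(1-G_\TT)^l$. There are fewer than $2^k$ compositions of $k$, so the part of degree $k$ has norm at most $(Ck)^k$. Hence $|c_{k,D}|\le(Ck)^k$. Summing the same bound over all $I$ with $|I|\le k/2$, using Lemma \ref{inverse} and \eqref{binom} with $K=k$, proves \eqref{Gamma1}.

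The polynomials $p_k$ and $f_k$ have degree at most $(k+1)/2\le3k/4$, which gives the stated range of $n$. On the complex circle $|s|=1/k$ we have $|d|=k/2$, and the binomial coefficients in \eqref{pk} and \eqref{fk} have modulus at most $k^D/D!\le\ex^k$. So $s^kp_k$ and $s^kf_k$ are bounded by $C^k$ on this circle, and Cauchy's estimate bounds $q_{k,n}$. Finally, for $n\ge1$, each of $\a_n$ and $\varphi_n$ has the form $\sum_{k\le4n}q_{k,n}t^k$.
\end{proof}

\section{Correlation estimates\label{sec:corr}}
It is convenient to allow more general couplings. A \emph{hybrid} model has Gibbs weight $\exp(\sum_ej_e\si_e)$, where the $j_e$ are independent, and each is either zero, or uniform on $\{\pm\b\}$, or centred Gaussian with variance $\b^2$. Let $\cG(B)$ be the maximum of $\EE\la\si_B\ra^2$ over the finitely many hybrid models on $\TT$. Then
\[
\EE\,a_H(B)^2\le\cG(B)\le1\qquad\text{for every subgraph }H.
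\]
Fix $t_0<1$, and set $\theta=(1+t_0)/2$.

\begin{lem}\label{simon}
If $d$ is sufficiently large, then for $t\le t_0$ and $v\in B$,
\[
\cG(B)\le\theta s\sum_{e\ni v}\cG(B\sd e).
\]
\end{lem}
\noindent This is an inequality of the type introduced by Simon for ferromagnets \cite{Simon}. The passage from signs to Gaussians is Lindeberg's argument, used for spin glasses in \cite{CH}.

\begin{proof}
Suppose first that all the non-zero couplings at $v$ are Gaussian. Call them $g$, and condition on the other couplings. Let $Z(g)$ be the partition function, and let $F(g)=Z(g)\la\si_B\ra$. Let $\nu$ be the probability measure with density proportional to
\[
Z(g)^{-2}\exp\bigl(-|g|^2/(2\b^2)\bigr).
\]
As $\log Z$ is convex, this density has the form $\ex^{-V}$ with $\operatorname{Hess}V\ge\b^{-2}$. For such a measure the Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} states that $\operatorname{Var}_\nu F\le\b^2\int|\nabla F|^2\,{\rm d}\nu$. Flipping $\si_v$ shows that $Z$ is even and $F$ is odd, so $\int F\,{\rm d}\nu=0$. Also $\partial_eF=Z\la\si_{B\sd e}\ra$. Cancelling the normalisation of $\nu$ and averaging over the other couplings, we obtain
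\be\label{gauss}
\EE\la\si_B\ra^2\le\b^2\sum_{e\ni v}\cG(B\sd e).
\ee

Now regard $a=\la\si_B\ra$, $b=\la\si_{B\sd e}\ra$ and $c=\la\si_e\ra$ as functions of the single coupling $j=j_e$. They satisfy
\[
a'=b-ac,\qquad b'=a-bc,\qquad c'=1-c^2.
\]
Thus $|(a^2+b^2)'|\le4(a^2+b^2)$, and the fourth derivative of $a^2$ is a quadratic form in $(a,b)$ with bounded coefficients. Its absolute value is therefore at most $C\ex^{4|j|}(a(0)^2+b(0)^2)$. The two non-zero laws for $j$ have the same first three moments, and $\b<1$. By Taylor's theorem, exchanging one for the other changes $\EE a^2$ by at most $C\b^4(\cG(B)+\cG(B\sd e))$.

Start with a hybrid model that attains $\cG(B)$, and make its non-zero couplings at $v$ Gaussian one at a time. With \eqref{gauss}, this gives
\[
(1-Cd\b^4)\,\cG(B)\le(\b^2+C\b^4)\sum_{e\ni v}\cG(B\sd e).
\]
The lemma follows, because $\b^2=ts+O(s^2)$.
\end{proof}

\begin{cor}\label{decay}
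If $d$ is sufficiently large, then for $t\le t_0$ and $0<\kappa\le1/2$,
\[
\sum_{|x|\ge n}G(x)\le\frac{\theta^n}{1-\theta}\quad(n\in\ZZ),\qquad
\cG(B)\le\kappa^{|\odd(B)|}+\theta^{\lfloor\kappa^2d\rfloor}.
\]
\end{cor}
\begin{proof}
Apply Lemma \ref{simon} to $B=\{0,x\}$ with $v=x$, and iterate. This bounds $G(x)$ by $\sum_k\theta^k\PP(S_k=x)$, where $S_k$ is simple random walk from $0$. The first claim follows.

Let $\gamma_j$ be the maximum of $\cG(B)$ over sets with $|\odd(B)|=j$. Replacing $B$ by $B\sd e$ adds the direction of $e$ to $\odd(B)$ or removes it. So for $j\ge1$,
\be\label{chain}
\gamma_j\le\theta\bigl[(j/d)\gamma_{j-1}+(1-j/d)\gamma_{j+1}\bigr].
\ee
By induction on $i$, we have $\gamma_j\le\theta^i$ whenever $j\ge i$. Let $n=\lfloor\kappa^2d\rfloor$ and $\psi_j=\kappa^j+\theta^n$. Then $\gamma_j\le\psi_j$ for $j=0$ and for $j\ge n$. For $0<j<n$, the sequence $\psi$ satisfies the reverse of \eqref{chain}, since $(j/d)\kappa^{j-1}+\kappa^{j+1}\le\kappa^j$. If $\mu=\max_j(\gamma_j-\psi_j)$ were positive, we would get $\mu\le\theta\mu$. Hence $\gamma\le\psi$.
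\end{proof}

\section{Bounds on the remainder\label{sec:rem}}
Define
\[
r_H^{(m)}(B)=a_H(B)-\sum_{0\le k<m}a_H^{(k)}(B).
\]
Thus $r_H^{(m)}=a_H$ for $m\le0$, and $r_H^{(m)}(\emptyset)=0$ for $m\ge1$. Given $\delta>0$, put $K=\lfloor\delta d\rfloor$ and $\eta=K/d$.

\begin{lem}\label{remainder}
Let $\delta$ be sufficiently small and then $d$ sufficiently large, depending on $t_0$. For $t\le t_0$ and $|x|\le2K$,
\[
\EE\,r^{(2K+1)}(\{0\}\sd\{x\})^2\le4^{-K}.
\]
\end{lem}

Let $m\ge1$ and $v\in B$. Multiply \eqref{cavity} by $W$. The resulting identity holds both numerically and formally, so we may subtract its part of degree less than $m$. This leaves
\be\label{rec}
W\,r_H^{(m)}(B)=V_0-\sum_{k=1}^{m-1}a_H^{(k)}(B)\,V_k,
\ee
where
\begin{align*}
V_0&=\sum_{|S|\text{ odd}}\tau_S\,r_{H-v}^{(m-|S|)}\bigl((B\setminus v)\sd S\bigr),\\
V_k&=\sum_{|S|\text{ even},\ S\ne\emptyset}\tau_S\,r_{H-v}^{(m-k-|S|)}(S),\qquad k\ge1.
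\end{align*}
The remainders on the right do not depend on the signs at $v$. Moreover, $W$ is the expectation on $H-v$ of $\cosh(\b\sum_yJ_{vy}\si_y)$, divided by $(\cosh\b)^{\deg v}$. Hence
\be\label{W}
W\ge(1-w)^d\ge1/2.
\ee

We iterate \eqref{rec}, always taking for $v$ the first point of $B$ in some fixed order. From a state $(H,B,m)$ with $m\ge1$ and $B\ne\emptyset$ there are two kinds of step.
\begin{itemize}
\item A \emph{move} has $k=0$ and $|S|$ odd. It replaces $B$ by $(B\setminus v)\sd S$.
\item A \emph{restart} has $1\le k<m$ and $S$ non-empty of even size. It records the factor $a_H^{(k)}(B)$, and replaces $B$ by $S$.
\end{itemize}
In both cases $H$ becomes $H-v$, and $m$ becomes $m-k-|S|$. A \emph{history} is a sequence of steps that ends on first reaching $m\le0$. Call the edges from $v$ to $S$, over all the steps, its \emph{chain edges}. Let $\ell$ be their number, and let $L=\sum(k+|S|)$ be the \emph{degree} of the history. Let $P$ be the product of the recorded factors, which has degree $L-\ell$. Let $B_*$ be the final set.

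\begin{lem}\label{histories}
$\displaystyle\EE\,r_H^{(m)}(B)^2\le\sum_{\rm histories}72^L\,w^\ell\,\EE[P^2]\,\cG(B_*)^{1/2}$.
\end{lem}
\begin{proof}
We use Bonami's inequality \cite{Bonami}: for independent uniform signs $\xi_i$,
\[
\Bigl\|\sum_Sc_S\prod_{i\in S}\xi_i\Bigr\|_4^2\le\sum_S3^{|S|}c_S^2.
\]
It gives $\|P\|_4^2\le3^L\EE P^2$. So it is enough to prove that for every function $Q$ of the signs,
\be\label{ind}
\EE\bigl[Q^2r_H^{(m)}(B)^2\bigr]\le\sum_{\rm histories}24^Lw^\ell\,\|QP\|_4^2\,\cG(B_*)^{1/2}.
\ee
We use induction on $m$. If $m\le0$, there is only the empty history, and \eqref{ind} follows from Cauchy--Schwarz and $|a_H|\le1$. If $m\ge1$ and $B=\emptyset$, both sides vanish.

Otherwise, let $P_0=1$ and $P_k=a_H^{(k)}(B)$ for $k\ge1$. By \eqref{rec}, \eqref{W} and Cauchy--Schwarz,
\[
r_H^{(m)}(B)^2\le8\sum_{k=0}^{m-1}2^kP_k^2V_k^2.
\]
Let $\EE_v$ average over the signs of the edges of $H$ at $v$, and put $Q_k=(\EE_v[Q^4P_k^4])^{1/4}$. Write $V_k=\sum_S\tau_Sr_{k,S}$. Then
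\[
\EE_v[Q^2P_k^2V_k^2]\le Q_k^2\,(\EE_vV_k^4)^{1/2}\le Q_k^2\sum_S(3w)^{|S|}r_{k,S}^2.
\]
Apply the inductive hypothesis to each $\EE[Q_k^2r_{k,S}^2]$. The product $P'$ recorded in the later steps depends only on $H-v$, so $\|Q_kP'\|_4=\|QP_kP'\|_4$. Since $8\cdot2^k3^{|S|}\le24^{k+|S|}$, this proves \eqref{ind}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{remainder}]
Let $I_0$ be the set of directions in which $x$ has a non-zero coordinate, so that $|I_0|\le2K$. Call the other directions \emph{free}.

In Lemma \ref{histories}, bound $\EE P^2$ by the total weight of the terms of $P\cdot P$. A \emph{diagram} is a history together with one such term of non-zero weight; its weight is $w^\ell$ times that of the term. Count each chain edge twice, and each edge of a monomial according to its exponent. The total count is $2L$, and every edge has an even count. In particular a diagram uses at most $L$ directions.

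We claim that a free direction $i\notin\odd(B_*)$, if used at all, has count at least $4$. This is clear if it appears on two chain edges. If it appears on none, then it is odd for none of the sets in the history. Lemma \ref{directions} then puts it on two distinct edges, and each has count at least $2$. Suppose that it appears on exactly one chain edge. After that step it belongs to $\odd(B)$, and it stays there until the next restart. Such a restart must occur, as $i\notin\odd(B_*)$. By Lemma \ref{directions}, both monomials chosen from the factor recorded there use $i$. This proves the claim. The number $D$ of free directions in a diagram therefore satisfies
\be\label{D}
D\le\tfrac12\bigl(L+|\odd(B_*)|\bigr).
\ee

Next we bound the total weight of the diagrams of degree $L\le3K$ with $D\le D_0$, where $D_0\le L$. Fix a set $I$ of at most $D_0$ free directions, and consider diagrams confined to $I\cup I_0$. There are at most $C^L$ choices for the sequence of pairs $(k,|S|)$. Given these, there are at most $(10K)^\ell$ choices for the sets $S$. There are at most $2K+1$ steps, so the recorded sets lie within distance $4K$ of $0$. Also $P\cdot P$ has degree at most $4K$. Lemma \ref{lowdim} with $\rho=5K$ bounds the weight of its terms by $(CKw)^{L-\ell}$. Now $Kw\le\eta$, and we sum over $I$ using \eqref{binom}. The total weight, even with the factor $72^L$ included, is at most
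\be\label{count}
C^K\eta^{L-D_0}.
\ee

Let $S_*$ be the set $S$ in the last step. Then $2K<L\le2K+|S_*|$. We divide the histories into three classes.
\begin{itemize}
\item[(i)] $|S_*|\le K$ and $|\odd(B_*)|\le L/2$. By \eqref{D} we may take $D_0=3L/4$ in \eqref{count}. The contribution is at most $C^K\eta^{K/2}$.
\item[(ii)] $|S_*|\le K$ and $|\odd(B_*)|>L/2$. Take $D_0=L$ and use Corollary \ref{decay}. The contribution is at most $C^K(\kappa^K+\theta^{\lfloor\kappa^2d\rfloor})^{1/2}$.
\item[(iii)] $|S_*|>K$. Use $\cG\le1$. The sum of $(72w)^{|S_*|}$ over the choices of $S_*$ is at most $\sum_{j>K}72^j/j!\le C^K/K!$. What is left of the diagram has degree at most $2K$. The argument for \eqref{count}, with $D_0$ equal to this degree, bounds its total weight by $C^K$. The contribution is at most $C^K/K!$.
\end{itemize}
The constants $C$ are absolute. Choose $\kappa$ small. Then choose $\delta$ small, and in particular so small that $\theta^{\lfloor\kappa^2d\rfloor}\le\kappa^K$ for large $d$. When $d$ is large, the three contributions add up to at most $4^{-K}$.
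\end{proof}

\section{Proof of Theorem \ref{main}\label{sec:proof}}
Fix $t_0<1$ and a sufficiently small $\delta$, and keep $K=\lfloor\delta d\rfloor$ and $\eta=K/d$. Constants that appear in the form $C^K$ are still absolute. Other constants may now depend on $t_0$ and $\delta$. We first show that for $d\ge d_0$ and $t\le t_0$,
\be\label{expo}
\Bigl|\chi^{-1}-(1-t)-\sum_{k=2}^Kp_k(d)w^k\Bigr|+\Bigl|f-\sum_{k=2}^Kf_k(d)w^k\Bigr|\le C\ex^{-cd}.
\ee

We start with $f$. Lemma \ref{remainder} gives $|u-\sum_{k\le K}u_kw^k|\le2^{-K}\sqrt w$. By \eqref{fk},
\[
\frac d{1-w}\sum_{k=2}^Ku_kw^k=\sum_{k=2}^K2kf_kw^k+2Kf_Kw^K\frac w{1-w},
\]
and $|f_K|w^K\le C^K\eta^{K/4}$ by Lemma \ref{coeff}. Insert these bounds in \eqref{energy}, divide by $2w$, and integrate from $w=0$, where $f=0$. This proves the part of \eqref{expo} that concerns $f$.

Now let $|y|\le2K$ and $B=\{0\}\sd\{y\}$, and let $i,i'\le2K$. Consider a term of $a^{(i)}(B)a^{(i')}(B)$ with non-zero weight. By Lemma \ref{directions}, it uses at most $(i+i')/4$ directions besides those in which $y$ has a non-zero coordinate. Lemma \ref{lowdim} and \eqref{binom} give
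\[
\bigl|\EE\,a^{(i)}(B)a^{(i')}(B)\bigr|\le C^K\eta^{(i+i')/4}.
\]
By Lemma \ref{remainder}, $G(y)$ differs from $\EE(\sum_{i\le2K}a^{(i)}(B))^2$ by at most $3\cdot2^{-K}$. Hence
\be\label{Gexp}
\Bigl|G(y)-\sum_{i=0}^jg_i(y)w^i\Bigr|\le3\cdot2^{-K}+C^K\eta^{j/2},\qquad 0\le j\le K.
\ee

Let $*$ denote convolution on $\TT$, and set $E=\sum_{k=0}^Kw^k\,\Gamma_k*G-1_{\{0\}}$. The two formal series are inverse to each other, so
\[
E=\sum_{k=0}^Kw^k\,\Gamma_k*\Bigl(G-\sum_{i=0}^{K-k}g_iw^i\Bigr).
\]
The function $w^k\Gamma_k$ is supported on $|x|\le k$. Its $\ell^1$ norm is at most $1$ for $k=0,1$, and at most $(C_2\eta)^{k/2}$ for $2\le k\le K$, by \eqref{Gamma1}. So \eqref{Gexp} implies, for small $\delta$, that
\[
|E(x)|\le C\,2^{-K},\qquad |x|\le K.
\]
The ball of radius $n\le d$ has at most $(4\ex d/n)^n$ points. Take $n=\lfloor\delta'd\rfloor$, with $\delta'<\delta$ so small that this is at most $2^{K/2}$. Outside the ball we use the definition of $E$, Corollary \ref{decay} and $\theta\ge1/2$:
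\[
\sum_{|x|>n}|E(x)|\le\sum_{k=0}^K\|w^k\Gamma_k\|_1\frac{\theta^{n-k}}{1-\theta}\le C\theta^n.
\]
Thus $\|E\|_1\le C\ex^{-cd}$. On the other hand,
\[
\sum_xE(x)=\Bigl(1-t+\sum_{k=2}^Kp_k(d)w^k\Bigr)\chi-1.
\]
Dividing by $\chi\ge1$ completes the proof of \eqref{expo}.

It remains to deduce the Borel type bounds. Suppose first that $d\ge d_0$ and $4M\le K$. Expand either of the sums in \eqref{expo} as $\sum_{k,n}q_{k,n}t^ks^n$, using Lemma \ref{coeff}. A term with $n<M$ has $k\le4n\le K$, so all such terms of the formal series are present. The other terms add up, in absolute value, to at most
\[
\sum_{n=M}^K4n\,(4C_2^4ns)^n\le\sum_{n=M}^K(16C_2^4ns)^n\le2\,(16C_2^4Ms)^M.
\]
In the last step, consecutive summands have ratio at most $1/2$ because $\delta$ is small. Since $M^M\le\ex^MM!$ and $\ex^{-cd}\le M!/(cd)^M$, the theorem follows in this case.

In every other case $Ms\ge c'$, for some constant $c'\in(0,1)$. We have $0<\chi^{-1}\le1$. Jensen's inequality and $Z\ge2^{|\TT|}$ give $\frac d2\log(1-w)\le f\le0$, so $|f|\le1$. For $0\le n<M$, the inequality $M!/n!\ge(M/\ex)^{M-n}$ gives
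\[
s^nn!\le(\ex/c')^Ms^MM!
\]
By Lemma \ref{coeff}, the quantities $\chi^{-1}$ and $f$ and their partial sums are then each at most $C^Ms^MM!$ in absolute value. This proves Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{sharp}\label{sec:sharp}}
Fix $t\ge1$, and suppose that $\chi$ stays bounded along a sequence of tori with $d\to\infty$. Fix $k\ge1$. Let $\Omega$ be the set of $k$-step paths from $0$ that use $k$ distinct directions. These paths are equivalent under the symmetries of $\TT$, and $|\Omega|w^k\to t^k$. Take $\om=(\om_0,\dots,\om_k)\in\Omega$.

We first show that $\EE a(B)^2\to0$ for every non-empty $B\subset\{\om_0,\dots,\om_k\}$. We may assume that $|B|$ is even. Let $\om_j$ be the last point of $B$, so that $j\ge1$, and let $B'=B\setminus\om_j$. Let $Y$ be the set of the $2(d-j+1)$ possible values of $\om_j$, given the earlier steps. By Cauchy--Schwarz, $\sum_{y\in Y}\la\si_y\si_{B'}\ra^2$ is at most the operator norm of the matrix $(\la\si_y\si_{y'}\ra)_{y,y'\in Y}$. Bounding this by the Hilbert--Schmidt norm and using symmetry,
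\[
|Y|\,\EE a(B)^2\le\Bigl(\sum_{y,y'\in Y}G(y-y')\Bigr)^{1/2}\le(|Y|\chi)^{1/2},
\]
as required.

Let $b(B)$ be the expectation of $\si_B$ when the edges of $\om$ are deleted. Then $|b(B)-a(B)|\le2k\b$, so $b(B)\to0$ in probability for the same sets $B$. Let $\tau_1,\dots,\tau_k$ be the variables on the edges of $\om$. With $F$ ranging over the subsets of these edges,
\[
a(\{0,\om_k\})=\Phi(\tau_1,\dots,\tau_k;b):=\frac{\sum_F\tau^F\,b(\partial F\sd\{0,\om_k\})}{\sum_F\tau^F\,b(\partial F)}.
\]
Here $b(\emptyset)=1$, and the function $\Phi$ is smooth on $\{|\tau_i|\le1/(4k),\ |b|\le1\}$. It equals $\tau_1\cdots\tau_k$ when $b$ vanishes on non-empty sets. Write $\tau^\om=\tau_1\cdots\tau_k$. The average of $\tau^\om\Phi$ over the $k$ signs is $w^k$ times the average of $\partial_1\cdots\partial_k\Phi$ over the cube $[-\sqrt w,\sqrt w]^k$. By bounded convergence,
\[
\EE\bigl[\tau^\om a(\{0,\om_k\})\bigr]=(1+o(1))\,w^k.
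\]

Let $F_x$ be the sum of $\tau^\om$ over the paths in $\Omega$ that end at $x$. Distinct paths give orthogonal variables, so $\sum_x\EE F_x^2=|\Omega|w^k$. By Cauchy--Schwarz,
\[
\sum_{|x|=k}G(x)\ge\frac{\bigl(\sum_{|x|=k}\EE[F_x\,a(\{0,x\})]\bigr)^2}{\sum_x\EE F_x^2}=(1+o(1))\,t^k.
\]
This holds for every $k$, and $\sum_kt^k=\infty$. So $\chi$ cannot stay bounded, and Theorem \ref{sharp} follows.\qed

\begin{thebibliography}{99}
\bibitem{ALR} M. Aizenman, J. L. Lebowitz and D. Ruelle. Some rigorous results on the Sherrington--Kirkpatrick spin glass model. \emph{Comm. Math. Phys.} 112:3--20, 1987.
\bibitem{BvH} A. S. Bandeira and R. van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. \emph{Ann. Probab.} 44:2479--2506, 2016.
\bibitem{Bonami} A. Bonami. \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. \emph{Ann. Inst. Fourier} 20(2):335--402, 1970.
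\bibitem{BL} H. J. Brascamp and E. H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22:366--389, 1976.
\bibitem{CH} P. Carmona and Y. Hu. Universality in Sherrington--Kirkpatrick's spin glass model. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 42:215--222, 2006.
\bibitem{EA} S. F. Edwards and P. W. Anderson. Theory of spin glasses. \emph{J. Phys. F} 5:965--974, 1975.
\bibitem{FH} R. Fisch and A. B. Harris. Series study of a spin-glass model in continuous dimensionality. \emph{Phys. Rev. Lett.} 38:785--787, 1977.
\bibitem{FS} M. E. Fisher and R. R. P. Singh. Critical points, large-dimensionality expansions, and the Ising spin glass. In \emph{Disorder in Physical Systems}, pages 87--111. Oxford University Press, 1990.
\bibitem{FZ} J. Fr\"ohlich and B. Zegarli\'nski. The high-temperature phase of long-range spin glasses. \emph{Comm. Math. Phys.} 110:121--155, 1987.
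\bibitem{GMY} A. Georges, M. M\'ezard and J. S. Yedidia. Low-temperature phase of the Ising spin glass on a hypercubic lattice. \emph{Phys. Rev. Lett.} 64:2937--2940, 1990.
\bibitem{Graham} B. T. Graham. Borel-type bounds for the self-avoiding walk connective constant. \emph{J. Phys. A} 43:235001, 2010.
\bibitem{HS} T. Hara and G. Slade. The self-avoiding-walk and percolation critical points in high dimensions. \emph{Combin. Probab. Comput.} 4:197--215, 1995.
\bibitem{HofS} R. van der Hofstad and G. Slade. Asymptotic expansions in $n^{-1}$ for percolation critical values on the $n$-cube and $\ZZ^n$. \emph{Random Structures Algorithms} 27:331--357, 2005.
\bibitem{Newman} C. M. Newman. \emph{Topics in Disordered Systems}. Birkh\"auser, 1997.
\bibitem{SK} D. Sherrington and S. Kirkpatrick. Solvable model of a spin-glass. \emph{Phys. Rev. Lett.} 35:1792--1796, 1975.
\bibitem{Simon} B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77:111--126, 1980.
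\bibitem{Sokal} A. D. Sokal. An improvement of Watson's theorem on Borel summability. \emph{J. Math. Phys.} 21:261--263, 1980.
\end{thebibliography}

\end{document}
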